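\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,algorithm,algpseudocode,hyperref}
\usepackage[title]{appendix}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\zz}{\mathbf{z}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dgh}{d_{\mathrm{GH}}}
\newcommand{\tn}[1]{[\![#1]\!]}

\begin{document}
\title{Minimax Estimation of Riemannian Manifolds from Noisy Distances and Random Geometric Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Relational data are often modeled by latent points on a Riemannian manifold, which are seen only through noisy distances or through the edges of a random graph.
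We ask how accurately the manifold itself can be recovered in the Gromov--Hausdorff distance.
We assume $n$ latent points, a known smooth link function, edge density $s\ge n^{2/k-1}$, and a $d$-dimensional manifold of smoothness $k\geq\max\{6,d/2+2\}$.
We prove that for $d\geq 3$ the minimax rate is $\big(\log n/(sn^2)\big)^{k/(2k+d)}$. For $d=2$ we determine it up to a factor $\sqrt{\log n}$.
For smooth manifolds and dense graphs this gives the accuracy $n^{-1+o(1)}$ in every dimension, whereas earlier guarantees were of the form $n^{-\Theta(1/d)}$.
The estimator regresses the data along estimated geodesics. Its bias is quadratic in the tilt of these geodesics, and six rounds of re-alignment make the bias negligible.
\end{abstract}

\section{Introduction}
In many data sets the objects have no coordinates, and only relations between pairs are recorded: travel times, dissimilarity scores, or links in a network.
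A standard model places the objects at latent points of a geometric space, and lets each observation depend on the distance between two of them \cite{HRH}.
When the space is a Riemannian manifold, its geometry is often the object of interest. There is then no ambient space in which to average, and both the manifold and the positions of the samples have to be inferred.

Fefferman, Ivanov, Kurylev, Lassas and Narayanan \cite{FIKLN} showed how to build a manifold from approximate distances on a net. Fefferman, Ivanov, Lassas and Narayanan \cite{FILN} posed the statistical version, with random points and noisy, possibly missing, distances, and gave a consistent reconstruction.
For random geometric graphs, early work took the latent space to be a sphere (e.g., \cite{ADC}).
Huang, Jiradilok and Mossel treated unknown embedded manifolds \cite{HJM24} and then intrinsic distances \cite{HJM25}. They recover the distances between the samples with error $n^{-\Theta(1/d)}$.
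Fefferman, Marty and Ren \cite{FMR} allow an unknown link, and use about $\delta^{-2d-2}$ samples for accuracy $\delta$.

The best precision we are aware of is due to Huang, Jiradilok and Mossel \cite{HJM26}. They estimate the distances between the samples with error $(sn)^{-2/(d+5)}$, up to logarithms, where $s$ is the edge density. For large $d$ they deduce the Gromov--Wasserstein rate $n^{-1/d+o(1)}$ (see also \cite{HJM26b} for general metric measure spaces).
A lower bound of order $n^{-6/(d+2)}/\log n$, for distances between samples under curvature bounds alone, appears in \cite{HJM25}.
All these works reach the manifold through the distances between its samples. To our knowledge, the optimal accuracy for the manifold itself has not been determined in any smoothness class.
By contrast, optimal rates for the geodesic distance are known when the points are observed in an ambient space \cite{ABL}.

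In this paper we determine that accuracy for sufficiently smooth manifolds. Theorems \ref{thm:main} and \ref{thm:lower} show that for $d\ge3$ the minimax Gromov--Hausdorff error is of order
\[
\Big(\frac{\log n}{sn^2}\Big)^{\frac{k}{2k+d}} .
\]
This is Stone's rate \cite{Stone} for a $\mathcal C^k$ function of $d$ variables and $sn^2$ observations, although the regression function here has $2d$ variables and its covariates are hidden.
The rate is polynomially smaller than $(sn)^{-1/2}$, the noise level of an average over all the observations of one vertex.
Our assumptions are stronger than those of \cite{HJM26,FMR} in two respects: we bound derivatives of the curvature, and the link is known and smooth. The sampling measure, as in those works, is only bounded from below.

The scheme is adapted from the work of Aizenbud and Sober \cite{AS} on embedded manifolds with tubular noise.
They observed that local regression above a tilted frame has a bias controlled by the tilt, and that the regression itself supplies a better frame. Iterating then removes the bias.
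In our problem the frame is the family of geodesics. Along the true geodesics the squared distance is a \emph{linear} function of the metric, and it can be inverted as in tomography. Along tilted geodesics the same relation holds with a bias quadratic in the tilt.

Several other ingredients have known origins. Coordinates built from nearly orthogonal clusters come from \cite{HJM24,HJM25}, and the recovery of short distances as differences of long ones is used in \cite{HJM26}. Our initialization is singular value truncation \cite{Chatterjee}. Repeated measurements are a classical remedy for errors in polynomial regressors \cite{HNIP}. The inversion is a filtered backprojection of tensor fields \cite{Natterer,Sharafutdinov,SU}; we construct it directly, since we need bounds under finite smoothness.

Section \ref{sec:setting} presents the model and the algorithm. The results are stated in Section \ref{sec:results} and proved in Section \ref{sec:proofs}, with supporting lemmas in the appendices. Section \ref{sec:app} gives an application and lists what remains open.

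\section{Problem Setting and Algorithm Description}\label{sec:setting}
We write $\dist$ for the geodesic distance and $B_R$ for the ball of radius $R$ about $0\in\RR^d$. The Gromov--Hausdorff distance $\dgh$ between two compact metric spaces is half the infimum of the distortions of correspondences between them.

\subsection{Summary of manifold and sampling assumptions}\label{sec:assumptions}
The integers $d\ge2$ and $k\ge\max\{6,d/2+2\}$, a constant $\Lambda\ge1$, the density $s$ and the link $p$ are known.
\begin{enumerate}
\item $(\MM,g)$ is a compact connected smooth $d$-dimensional Riemannian manifold without boundary. Its diameter is at most $\Lambda$, its injectivity radius is at least $1/\Lambda$, and $|\nabla^j\mathrm{Rm}|\le\Lambda$ for $0\le j\le k-2$.
\item $X_1,\dots,X_n$ are drawn independently from an unknown measure $\mu$ with $\mu(B(x,t))\ge t^d/\Lambda$ for all $x\in\MM$ and $t\le1/\Lambda$.
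\item We observe only $Y_{ij}=Y_{ji}$, $i\ne j$. Given the points, these are independent over unordered pairs, with
\[
\EE Y_{ij}=s\,p(\dist(X_i,X_j)),\qquad \EE|Y_{ij}|^q\le q!\,\Lambda^q s\quad(q\ge2).
\]
\item $p$ is non-increasing, $\Lambda$-Lipschitz and bounded by $\Lambda$ on $[0,\Lambda]$. On $[0,1/\Lambda]$ it has $\mathcal C^k$ norm at most $\Lambda$, and $p'\le-1/\Lambda$.
\item $n^{2/k}\le sn\le n$.
\end{enumerate}
Bernoulli $Y_{ij}$ give the random geometric graph of \cite{HJM25}. Distances with sub-exponential additive noise, each seen with probability $s$, correspond to $p(t)=-t$ after changing signs and recording missing values as $0$.

We use the scales
\[
\eps=\sqrt{\frac{\log n}{sn}},\qquad \nu=\sqrt{\frac{\log n}{sn^2}},\qquad h=\nu^{2/(2k+d)},\qquad \ell=h^{1+1/k},
\]
and we put $\kappa=1$ if $d\ge3$ and $\kappa=\sqrt{\log n}$ if $d=2$.
The constants $c,C$, and those implied by $\lesssim$, depend only on $d,k,\Lambda$, and $n$ is always large.
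``With high probability'' (w.h.p.) means with probability at least $1-n^{-A}$ for any prescribed $A$, on which the constants may also depend. We only intersect polynomially many such events.
For a function $\varphi$ on $\RR^d$ we write $\varphi_\lambda=\lambda^{-d}\varphi(\cdot/\lambda)$. We fix $K\in\mathcal C_c^\infty(B_1)$ with integral $1$ and vanishing moments of orders $1,\dots,k-1$.

\subsection{Algorithm Description}
The algorithm builds charts, estimates the distance inside each chart, and glues the charts together. It uses small constants $\theta_0\gg r\gg R_*\gg R_0\gg r_1\gg\rho$, chosen in this order and depending only on $d,k,\Lambda$. If some operation below is undefined, the output is a single point.

\subsubsection{Step 1 -- The initial coordinate systems}
Split the vertices into groups $\VV_0,\dots,\VV_{16}$ of nearly equal size. From the observations involving $\VV_0$, Lemma \ref{lem:coarse} computes rough distances $\Delta_{ij}$ between all other vertices, with accuracy $\rho$.
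The \emph{centers} are a maximal subset of $\VV_1$ whose pairwise rough distances exceed $4\rho$. For each center $\cc$ choose $a_1,\dots,a_d\in\VV_1$ with
\begin{equation}\label{eq:anchors}
|\Delta_{\cc a_l}-r|\le2\rho,\qquad|\Delta_{a_la_{l'}}-\sqrt2r|\le\theta_0r\quad(l\ne l').
\end{equation}
For each $l$ take $2N_0$ vertices $j\in\VV_1$ with $\Delta_{a_lj}\le2\rho$, where $N_0=\lfloor c\rho^{2d}n\rfloor$, and split them at random into halves $S_l,S_l'$. All these sets, over all centers, are chosen disjoint. The chart of $\cc$ is
\[
F_\cc(x)=\Big(\frac1{N_0}\sum_{j\in S_l}p(\dist(x,X_j))-p(r)\Big)_{l=1}^d .
\]
In this chart we denote the metric again by $g$, the squared distance by $Q$, and $W=P(Q)$, where $P(q)=p(\sqrt q)$.

A vertex $i\notin\VV_0\cup\VV_1$ with $\Delta_{\cc i}\le\theta_0r/2$ has the unknown coordinates $u_i=F_\cc(X_i)$. Replacing $p(\dist(X_i,X_j))$ by $Y_{ij}/s$ in $F_\cc$ gives an unbiased estimate $\hat u_i$. The same formula with $S'_l$ gives an independent estimate $u_i'$.
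We also give each pair $(i,j)$, $j\in\bigcup_l S_l$, an independent uniform color in $\{1,\dots,k\}$. Using $k\mathbf 1\{\text{color}=\beta\}Y_{ij}/s$ instead of $Y_{ij}/s$ gives unbiased estimates $\hat u_i^{(\beta)}$, $\beta=1,\dots,k$.

Next we attach local polynomial weights to a group $\VV$. Cover $B_{R_*}$ by a grid of cubes of side $\ell$, and divide each cube into $A_0^d$ equal subcubes, where $A_0$ is a large constant. In each subcube select the same number of vertices $i\in\VV$ whose $u'_i$ lies in it, so that each cube gets $N\asymp n\ell^d$ vertices.
For a cube with center $o$, let $\zz(u)$ be the vector of the monomials $((u-o)/\ell)^\alpha$, $|\alpha|<k$. Let $\hat\zz_i$ be obtained from $\zz(u_i)$ by evaluating the $\beta$-th linear factor of each monomial at $\hat u_i^{(\beta)}$. For $u$ in the cube set
\begin{equation}\label{eq:weights}
w_i(u)=\frac1N\zz(u_i')^T\hat G^{-1}\zz(u),\qquad\hat G=\frac1N\sum_i\hat\zz_i\,\zz(u_i')^T,
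\end{equation}
where $i$ runs over the vertices selected for the cube. All other weights at $u$ are zero.

For $m=0,\dots,6$, let $w,w'$ be the weights of $\VV_{2m+2},\VV_{2m+3}$, and define
\[
\widehat W_m(x,y)=\frac1s\sum_{i,j}w_i(x)\,w'_j(y)\,Y_{ij}.
\]
Finally, for distinct centers with $\Delta_{\cc\cc'}\le5r_1$, we estimate $T=F_\cc\circ F_{\cc'}^{-1}$ by $\widehat T=K_h*\sum_iw_i\hat u_i$. Here $w$ are the weights of $\VV_{16}$ in the chart $\cc'$, while $\hat u_i$ is computed in the chart $\cc$.

\subsubsection{Step 2 -- The iterated alignment}
Fix a chart and an approximation $\hat g$ of $g$. Let $\gamma$ and $\sigma$ be the geodesics of $\hat g$ and of $g$ from $y$ to $x$, parametrized by $[0,1]$, and put $V(x,y)=\gamma'(1)$. The first variation formula gives $\nabla_xQ=2g_x(\sigma'(1),\cdot)$, and $Q=g_x(\sigma'(1),\sigma'(1))$. Therefore
\begin{equation}\label{eq:key}
V\cdot\nabla_xQ-Q=g_x(V,V)-|V-\sigma'(1)|_g^2 .
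\end{equation}
Apart from the squared tilt, this is a known linear relation between $Q$ and $g$.
Lemma \ref{lem:tube} turns it into a weight $\omega$, depending only on $\hat g$, a pair $(x_0,y_0)$ and a bandwidth $H$, such that $\iint\omega Q\approx Q(x_0,y_0)$. The variance of the corresponding estimate is that of a $d$-dimensional kernel. With $Q_{\hat g}=\hat g_x(V,V)$, the update is
\begin{equation}\label{eq:update}
Q_{m+1}(x_0,y_0)=\iint\omega\,\Big(Q_{\hat g}+\frac{\widehat W_{m+1}-P(Q_{\hat g})}{P'(Q_{\hat g})}\Big)\,dx\,dy .
\end{equation}
Conversely, Lemma \ref{lem:metric} turns an estimate of $Q$ into a new $\hat g$.

The estimate $Q_m$ is defined on $\PP(R_m)$, where $\PP(R)=\{(x,y)\in B_R^2:|x-y|\ge\varsigma R\}$ and $R_{m+1}=\theta_1R_m/100$. Here $\theta_1$ is the constant of Lemma \ref{lem:metric}, and $\varsigma=1/(120L^2)$ with $L$ from Theorem \ref{thm:step1}. We compute $Q_m$ on a grid of mesh $1/n$ and extend it by the nearest grid point.

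\begin{algorithm}[H]
\caption{Step 2: estimating the squared distance in one chart}\label{alg:step2}
\begin{algorithmic}[1]
\State Set $H_m=\max\{h,\,h^{(8/7)^m/2}\}$, so that $H_0=h^{1/2}$ and $H_6=h$.
\State $Q_0=P^{-1}\big((K_{H_0}\otimes K_{H_0})*\widehat W_0\big)$ on $\PP(R_0)$.
\For{$m=0$ to $5$}
\State Compute $\hat g$ on $B_{\theta_1R_m}$ from $Q_m$ with bandwidth $H_m$ (Lemma \ref{lem:metric}).
\State Compute the weights $\omega$ from $\hat g$ with bandwidth $H_{m+1}$ (Lemma \ref{lem:tube}).
\State Compute $Q_{m+1}$ on $\PP(R_{m+1})$ by \eqref{eq:update}.
\EndFor
\State \Return $Q_6$
\end{algorithmic}
\end{algorithm}

\subsubsection{Step 3 -- Gluing the charts}
Put $r_1=R_6/(20L)$. The points of the estimate are the pairs $z=(\cc,u)$ with $u\in h^k\mathbb Z^d\cap B_{8L\rho}$. Such a pair stands for $x_z=F_\cc^{-1}(u)\in\MM$, which need not be a sample point.

We say that $z$ and $z'=(\cc',u')$ are \emph{linked} if $r_1/2\le\Delta_{\cc\cc'}\le5r_1$. In that case we set $D_1(z,z')=Q_6(u,\widehat T(u'))^{1/2}$, computed in the chart $\cc$.
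If $\Delta_{\cc\cc'}>2r_1$, let $D_2(z,z')$ be the least $D_1$-length of a chain of linked points from $z$ to $z'$. Otherwise, let $D_2(z,z')$ be the maximum of $|D_1(z,z'')-D_1(z',z'')|$ over the points $z''$ linked to both.
The output $\widehat\MM$ is the finite metric space defined by the pseudometric $\max_{z''}|D_2(z,z'')-D_2(z',z'')|$.

\section{Main Results}\label{sec:results}
The assumptions of Section \ref{sec:assumptions} are in force in all the statements.

\begin{Theorem}\label{thm:main}
There are $C$ and $n_0$, depending only on $d,k,\Lambda$, such that for $n\ge n_0$, with probability at least $1-1/n$,
\[
\dgh(\widehat\MM,\MM)\le C\kappa\Big(\frac{\log n}{sn^2}\Big)^{\frac k{2k+d}} .
\]
\end{Theorem}

For the converse we need the noise to be non-degenerate. We suppose that the law $\Pi_t$ of $Y_{ij}$ depends only on $t=\dist(X_i,X_j)$, and that
\begin{equation}\label{eq:KL}
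\mathrm{KL}(\Pi_t\|\Pi_{t'})\le\Lambda' s\,(t-t')^2
\end{equation}
for some constant $\Lambda'$. This holds for random geometric graphs with $p$ bounded away from $0$ and $1$, and for distances with Gaussian noise that are seen with probability $s$.

\begin{Theorem}\label{thm:lower}
Assume \eqref{eq:KL}, and let $\Lambda$ be larger than a constant depending on $d,k$. There is $c=c(d,k,\Lambda')>0$ such that, for large $n$, every estimator $\widetilde\MM$ with values in compact metric spaces satisfies
\[
\sup_{(\MM,g,\mu)}\Pr\Big(\dgh(\widetilde\MM,\MM)\ge c\Big(\frac{\log n}{sn^2}\Big)^{\frac k{2k+d}}\Big)\ge\frac12 .
\]
\end{Theorem}

Theorem \ref{thm:main} follows from the next two theorems, one for each of the first two steps. For a bounded function $a$ of $d$ or $2d$ variables, put
\[
\tn a=\nu\|a\|_2+h^{k+1}\|a\|_1+\nu h^{d/2}\|a\|_\infty .
\]

\begin{Theorem}\label{thm:step1}
W.h.p.\ the number of centers is bounded, they are $6\rho$-dense in $\MM$, and the following hold for each center $\cc$.
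\begin{enumerate}
\item[(i)] $F_\cc$ is an $L$-bi-Lipschitz chart on $B(X_\cc,\theta_0r)$, $|F_\cc(X_\cc)|\le L\rho$, and the image of $B(X_\cc,\theta_0r/4)$ contains $B_{2R_*}$. On $B_{2R_*}$, $g$ has bounded $\mathcal C^{k-1}$ norm. On sets where $|x-y|$ is bounded below, $Q$ and $W$ have bounded $\mathcal C^k$ norms. These bounds, $L\ge1$ and $R_*$ do not depend on $\rho$.
\item[(ii)] Let $\omega$ be supported in $\{(x,y)\in B_{R_*}^2:|x-y|\ge c\}$. It may depend on the $\widehat W_{m'}$ with $m'<m$. Then w.h.p.
\[
\Big|\iint\omega\,(\widehat W_m-W)\Big|\lesssim\tn\omega .
\]
\item[(iii)] For each $\cc'\neq\cc$ with $\Delta_{\cc\cc'}\le5r_1$ and each $u\in B_{8L\rho}$, w.h.p.\ $|\widehat T(u)-T(u)|\lesssim h^k$.
\end{enumerate}
\end{Theorem}

\begin{Theorem}\label{thm:step2}
W.h.p., in every chart, the output of Algorithm \ref{alg:step2} satisfies $|Q_6-Q|\lesssim\kappa h^k$ on $\PP(R_6)$.
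\end{Theorem}

\section{Proofs}\label{sec:proofs}
We condition on the latent points, on the observations involving $\VV_0$, and on the random splits, and we assume that \eqref{eq:balls} and the conclusion of Lemma \ref{lem:coarse} hold. The charts are then fixed, and the remaining observations are independent.

\subsection{Proof of Theorem \ref{thm:step1}}
\paragraph{The charts.}
The centers are $3\rho$-separated, so there are $O(\rho^{-d})$ of them by Assumption 2. The points of $\VV_1$ are $\rho$-dense by \eqref{eq:balls}, so the centers are $6\rho$-dense by maximality. Also by \eqref{eq:balls}, there are enough vertices to choose the sets $S_l,S_l'$ disjoint.

Normal coordinates at $X_\cc$ are $(1+O(r^2))$-bi-Lipschitz on $B(X_\cc,2r)$. Hence vertices within $\rho$ of the images of $r$ times an orthonormal basis satisfy \eqref{eq:anchors}. Conversely, \eqref{eq:anchors} implies that the unit directions $n_l$ of the points $X_{a_l}$ satisfy $n_l\cdot n_{l'}=O(\theta_0)$ for $l\neq l'$.
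On $B(X_\cc,\theta_0r)$, for $j\in S_l$, we have $\nabla\dist(\cdot,X_j)=-n_l+O(\theta_0)$ and $p'(\dist(\cdot,X_j))=p'(r)(1+O(\theta_0))$. Thus the differential of $F_\cc$ is uniformly close to $|p'(r)|$ times a fixed orthogonal matrix. So $F_\cc$ is bi-Lipschitz, and its image contains a ball of radius comparable to $\theta_0 r$ about $F_\cc(X_\cc)=O(\rho)$.

By \eqref{eq:dist}, $F_\cc$ has bounded covariant derivatives up to order $k$. The coordinate vector fields are smooth functions of its differential, so they have bounded covariant derivatives up to order $k-1$. This gives the bound on $g$, and with \eqref{eq:dist} the bounds on $Q$ and $W$. This proves (i).

\paragraph{Linear functionals.}
Write $W_{ij}=W(u_i,u_j)$. By Lemma \ref{lem:weights}, w.h.p.\ all the weights are $O(1/N)$. We split $\iint\omega(\widehat W_m-W)$ into three terms.

The first is $\sum_{i,j}A_{ij}(Y_{ij}/s-W_{ij})$, where $A_{ij}=\iint\omega\,w_iw'_j$. The weights are independent of these $Y_{ij}$. Moreover, $|A_{ij}|$ is at most $CN^{-2}$ times the integral of $|\omega|$ over a product of two cubes. Hence $\sum A_{ij}^2\lesssim\|\omega\|_2^2/n^2$ and $\max|A_{ij}|\lesssim\|\omega\|_\infty/n^2$. By \eqref{eq:bernstein} this term is $O(\nu\|\omega\|_2+\nu^2\|\omega\|_\infty)$, and $\nu\le h^{d/2}$.

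The other two terms are
\[
\sum_j\int a_j(x)\Big(\sum_iw_i(x)W_{ij}-W(x,u_j)\Big)dx,\qquad
\iint\omega\Big(\sum_jw'_j(y)W(x,u_j)-W(x,y)\Big),
\]
where $a_j(x)=\int\omega(x,y)w_j'(y)\,dy$. To the former we apply Lemma \ref{lem:weights} conditionally on $w'$, with the family $(a_j,W(\cdot,u_j))_j$. To the latter we apply it with the family $(\omega(x,\cdot),W(x,\cdot))_x$. Since $\sum_j|w'_j|\lesssim1$, Minkowski's and H\"older's inequalities show that $\sum_j\tn{a_j}$ and $\int\tn{\omega(x,\cdot)}dx$ are $O(\tn\omega)$. This proves (ii).

\paragraph{Transition maps.}
The map $T$ has bounded $\mathcal C^k$ norm near $B_{8L\rho}$, so $K_h*T=T+O(h^k)$. Let $a=K_h(u-\cdot)$. Since $\nu=h^{k+d/2}$, we have $\tn a\lesssim h^k$. Lemma \ref{lem:weights}, in the chart $\cc'$, gives $\int a\,(\sum_iw_iF_\cc(X_i)-T)=O(h^k)$.
The remaining term is $\sum_i(\int aw_i)(\hat u_i-F_\cc(X_i))$. The two charts use disjoint sets of vertices, so the $\hat u_i$ are independent of $w$. By \eqref{eq:bernstein} this term is $O(\nu\|a\|_2+\nu^2\|a\|_\infty)=O(h^k)$. \qed

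\subsection{Proof of Theorem \ref{thm:step2}}
We show by induction that w.h.p.
\begin{equation}\label{eq:induction}
|Q_m-Q|\lesssim H_m^k+\kappa h^k\quad\text{on }\PP(R_m).
\end{equation}
It suffices to consider grid points, because $1/n\le h^k$.

For $m=0$, the product kernel has $L^1$, $L^2$ and $L^\infty$ norms of orders $1$, $h^{-d/2}$ and $h^{-d}$. By Theorem \ref{thm:step1}(ii), the smoothed $\widehat W_0$ is within $O(H_0^k+h^k)$ of $W$. Inverting $P$ gives \eqref{eq:induction}.

Assume \eqref{eq:induction} for some $m\le5$. Since $(8/7)^5<2$, we have $\kappa h^k\le H_m^k$. By Lemma \ref{lem:metric}, the tilt $\tau=\|\hat g-g\|_{\mathcal C^1}$ is $O(H_m^{k-2})$, and $\|\hat g-g\|_{\mathcal C^4}=o(1)$.
Write $H=H_{m+1}\ge h$. On the support of $\omega$, $|P'|$ is bounded below, and $Q_{\hat g}-Q=O(\tau)$ by Lemma \ref{lem:geodesics}. By Taylor's formula,
\[
Q=Q_{\hat g}+\frac{W-P(Q_{\hat g})}{P'(Q_{\hat g})}+O(\tau^2).
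\]
Substituting this in \eqref{eq:update} gives
\[
Q_{m+1}(x_0,y_0)=\iint\omega Q+\iint\frac{\omega}{P'(Q_{\hat g})}(\widehat W_{m+1}-W)+O(\tau^2\|\omega\|_1).
\]
By Lemma \ref{lem:tube}, the first term is $Q(x_0,y_0)+O(H^k+\tau^2/H)$ and the last is $O(\tau^2/H)$. By the same lemma and Theorem \ref{thm:step1}(ii), the middle term is at most a constant times
\[
\kappa\nu H^{-d/2}+h^{k+1}H^{-1}+\nu h^{d/2}H^{-d}\lesssim\kappa h^k .
\]
Finally, $H\ge H_m^{8/7}$, and $2k-4\ge\frac87(k+1)$ because $k\ge6$. Hence $\tau^2\lesssim H_m^{2k-4}\le H^{k+1}$. This proves \eqref{eq:induction} for $m+1$, and $H_6=h$. \qed

\subsection{Proof of Theorem \ref{thm:main}}
Let $\delta=\kappa h^k$ and write $D(z,z')=\dist(x_z,x_{z'})$. By Theorem \ref{thm:step1}(i), the points $x_z$ are $O(h^k)$-dense in $\MM$, and each lies within $9L^2\rho$ of its center.
Since $\rho\ll r_1$, linked pairs have $r_1/3\le D\le6r_1$, and all pairs with $r_1\le D\le4r_1$ are linked. For a linked pair, the choice of $r_1$ and $\varsigma$ puts $(u,\widehat T(u'))$ in $\PP(R_6)$. Theorems \ref{thm:step1}(iii) and \ref{thm:step2} then give $D_1=D+O(\delta)=D(1+O(\delta))$.

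Suppose that $\Delta_{\cc\cc'}>2r_1$. Every chain has $D_1$-length at least $(1-C\delta)D(z,z')$. For the reverse bound, cut a minimizing geodesic into boundedly many pieces with lengths in $[3r_1/2,3r_1]$, and move the cut points to the nearest $x_{z''}$. Hence $D_2=D+O(\delta)$.

Suppose that $\Delta_{\cc\cc'}\le2r_1$. The triangle inequality gives $D_2\le D+O(\delta)$. Extend the geodesic from $x_z$ to $x_{z'}$ by the length $3r_1/2$. It remains minimizing. A point $z''$ within $O(h^k)$ of its end is linked to both $z$ and $z'$, and it gives $D_2\ge D-O(\delta)$.

Thus $D_2=D+O(\delta)$ for all pairs. The final pseudometric is then $D+O(\delta)$, by the triangle inequality and by the choice $z''=z'$. Together with the density of the points $x_z$, this proves the theorem. \qed

\subsection{Proof of Theorem \ref{thm:lower}}
Consider the flat torus $\RR^d/(\mathbb Z\times2\mathbb Z^{d-1})$, with points $x=(x_1,x_\perp)$ and with $\mu$ the normalized Lebesgue measure. Fix a smooth $\varphi$ supported in the unit ball of $\RR^{d-1}$, with $|\varphi|\le1$, $\varphi(0)=-1$ and $\int\varphi=0$. Let $\lambda=c_1h$, and let $e$ be the first basis vector of $\RR^{d-1}$. For $a\in[1/4,1/2]\cap10\lambda\mathbb Z$, let $\MM_a$ be the torus with the flat metric multiplied by $1+\vartheta$, where
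\[
\vartheta(x)=\lambda^k\big[\varphi(x_\perp/\lambda)+\varphi((x_\perp-ae)/\lambda)\big].
\]
The $\mathcal C^k$ norm of $\vartheta$ is bounded and its $\mathcal C^2$ norm tends to $0$, so Assumptions 1 and 2 hold. We call the circles $x_\perp=0$ and $x_\perp=ae$ the \emph{cores}. Each has length $\sqrt{1-\lambda^k}\le1-\lambda^k/2$.

\paragraph{Claim 1: $\dgh(\MM_a,\MM_{a'})\ge\lambda^k/32$ for $a\ne a'$.}
Otherwise there is a correspondence with distortion less than $\lambda^k/16$. Take four equally spaced points on a core of $\MM_a$, and join their partners in $\MM_{a'}$ cyclically by minimizing geodesics. This gives a loop of length less than $1$, with sides $1/4+o(1)$ and diagonals $1/2+o(1)$.

The loop is not contractible. If it were, it would lift to a Euclidean quadrilateral in which the squares of the diagonals add up to more than the squares of the sides. So it winds once in the direction $x_1$. Its flat length is $1+O(\lambda^k)$, so $x_\perp$ varies along it by $O(\lambda^{k/2})\le\lambda$. It must meet the support of the perturbation, since its length is less than $1$. Therefore it stays within $2\lambda$ of a core of $\MM_{a'}$.

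Do this for both cores of $\MM_a$, with the same four values of $x_1$. The two loops cannot follow the same core of $\MM_{a'}$. If they did, some two of their vertices would be within $1/8+o(1)$ of each other, whereas the cores of $\MM_a$ are at least $1/4-o(1)$ apart. Comparing distances now gives $a'-4\lambda\le a+O(\lambda^k)$. By symmetry $|a-a'|\le5\lambda$, so $a=a'$.

\paragraph{Claim 2: $\iint(\dist_a-\dist_{\rm flat})^2d\mu\,d\mu\lesssim\lambda^{2k+d}$.}
Work in the universal cover, with $|v|\le C$. A minimizing geodesic from $x$ to $x+v$ has acceleration $O(|v|^2\lambda^{k-1})$, so it is that close to the segment in $\mathcal C^1$. Its flat energy is at least $|v|^2$. Comparing the energies of the two curves gives
\[
\dist_a(x,x+v)^2=|v|^2\Big(1+\int_0^1\vartheta(x+tv)\,dt+O(\lambda^{2k-2})\Big).
\]
Distances on the torus are minima over boundedly many lifts. By Parseval's identity in $x$, the integral in the claim is therefore at most a constant times
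\[
\sum_\zeta|\hat\vartheta(\zeta)|^2\int_{|v|\le C}\min\{1,|v\cdot\zeta|^{-2}\}\,dv+\lambda^{4k-4}\lesssim\sum_{\zeta}\frac{|\hat\vartheta(\zeta)|^2}{1+|\zeta|}+\lambda^{4k-4}.
\]
Only frequencies with $\zeta_1=0$ contribute, and $|\hat\vartheta(\zeta)|\lesssim\lambda^{k+d-1}|\hat\varphi(\lambda\zeta_\perp)|$. Since $\hat\varphi$ is a Schwartz function vanishing at $0$, the sum is $O(\lambda^{2k+2d-2}\lambda^{2-d})$. Also $4k-4\ge2k+d$. This proves the claim.

\medskip
Revealing the latent points can only increase the divergence. By \eqref{eq:KL} and Claim 2, the divergence of the data under $\MM_a$ from the data under the flat torus is at most $C\Lambda'sn^2\lambda^{2k+d}=C\Lambda'c_1^{2k+d}\log n$.
There are $\asymp1/\lambda\ge n^{c}$ values of $a$. For small $c_1$, Fano's inequality \cite{Tsybakov} shows that every test errs with probability at least $1/2$ for some $a$. By Claim 1, an estimator with error less than $\lambda^k/64$ identifies $a$. \qed

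\section{A Possible Application}\label{sec:app}
Suppose that two networks on different vertex sets are observed, and we wish to know whether they share a latent geometry. Their sampling measures may differ, and there is no correspondence between their vertices. If both satisfy our assumptions with the same $n$ and $s$, then $\dgh(\widehat\MM_1,\widehat\MM_2)$ estimates $\dgh(\MM_1,\MM_2)$ with error $O(\kappa h^k)$. The diameter of each manifold is estimated at the same rate.

For a fixed $\mathcal C^\infty$ manifold and link, every $k$ is admissible. In the dense case, accuracy $\delta$ is thus reached with $\delta^{-1-o(1)}$ vertices in any dimension, although of order $\delta^{-d}$ vertices are needed for the sample to be $\delta$-dense.

We leave open the optimal rate for $k<\max\{6,d/2+2\}$, which includes the class defined by curvature bounds alone. We also leave open unknown links, average degrees below $n^{2/k}$, and the factor $\sqrt{\log n}$ for surfaces. The estimator involves no search over manifolds, but we have not analyzed its running time.

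\begin{appendices}
\section{Preliminaries}
\subsection{Scales and concentration}
For some $c>0$,
\begin{equation}\label{eq:scales}
h\le n^{-c},\qquad\eps\le n^{-c}\ell,\qquad n\ell^d\ge n^c,\qquad 1/n\le\nu\le h^{k+1}.
\end{equation}
For the second relation write $sn=n^\beta$ with $\beta\ge2/k$. Up to logarithms, $\eps=n^{-\beta/2}$ and $\ell\ge n^{-(1+\beta)/(2k)}$, and $\beta(k-1)>1$. The third relation follows from $\nu\ge1/n$ and $d(k+2)<2k^2$. The other two are immediate.

By Chernoff's bound and a net, w.h.p.\ each group $\VV$ satisfies
\begin{equation}\label{eq:balls}
\#\{i\in\VV:X_i\in B(x,t)\}\ge cnt^d\quad\text{for all }x\in\MM,\ (\log^2n/n)^{1/d}\le t\le1/\Lambda .
\end{equation}
By Bernstein's inequality, for fixed coefficients, w.h.p.
\begin{equation}\label{eq:bernstein}
\Big|\frac1s\sum_{i<j}A_{ij}(Y_{ij}-\EE Y_{ij})\Big|\lesssim\sqrt{\frac{\log n}s}\Big(\sum A_{ij}^2\Big)^{1/2}+\frac{\log n}s\max|A_{ij}| .
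\end{equation}
The same holds for the colored observations. Under the moment condition of Assumption 3, the matrix Bernstein inequality \cite[Theorem 6.2]{Tropp} gives the analogous bound $\|Y-\EE Y\|_{\rm op}\lesssim\sqrt{sn\log n}$ w.h.p.

\subsection{Distances and geodesics}
We use the following standard consequence of Assumption 1. There is $r_0=r_0(d,\Lambda)$ such that, for every $t>0$, the covariant derivatives on $\MM\times\MM$ satisfy
\begin{equation}\label{eq:dist}
|\nabla^j\dist|\le C(t)\quad\text{on }\{t\le\dist\le r_0\},\qquad1\le j\le k .
\end{equation}
Indeed, $\nabla\dist$ is given by the unit velocities at the two ends of the geodesic. The $j$-th variation of the geodesic with respect to its endpoints solves a Jacobi equation whose source involves lower variations and at most $j-1$ derivatives of the curvature. Induction on $j\le k-1$ gives \eqref{eq:dist}.

Now let $R\le R_0$, and let $\hat g$ be a metric on $B_R$ with $\|\hat g-g\|_{\mathcal C^4}=o(1)$. Its Christoffel symbols $\hat\Gamma$ have bounded $\mathcal C^3$ norm. Hence, for $z\in B_{R/4}$ and $|\xi|\le R/2$, the map $\exp_z(\xi)=z+\xi+O(|\xi|^2)$ has bounded $\mathcal C^3$ norm in $(z,\xi)$, and its differential in $\xi$ is $I+O(R)$.
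Any two points of $B_{R/5}$ are joined by a geodesic close to the segment, and it is a $\mathcal C^3$ function of its endpoints. The same holds for $g$, and these $g$-geodesics are minimizing in $\MM$ because they are short.

\begin{Lemma}\label{lem:geodesics}
Let $\gamma,\sigma$ be the geodesics of $\hat g,g$ from $y$ to $x$, where $x,y\in B_{R/5}$, and let $\tau=\|\hat g-g\|_{\mathcal C^1}$. Then
\[
\|\gamma-\sigma\|_{\mathcal C^1}\lesssim\tau,\qquad\int_0^1g(\gamma',\gamma')\,dt=Q(x,y)+O(\tau^2).
\]
\end{Lemma}
\begin{proof}
Subtracting the geodesic equations gives $\|\gamma''-\sigma''\|_\infty\le C\tau+CR\|\gamma-\sigma\|_{\mathcal C^1}$. The difference vanishes at both ends, so $\|\gamma-\sigma\|_{\mathcal C^1}\le C\|\gamma''-\sigma''\|_\infty$. For small $R_0$ the first bound follows. The second holds because $\sigma$ is a critical point of the $g$-energy, with critical value $Q$.
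\end{proof}

\section{Supporting lemmas for Step 1}
\begin{Lemma}\label{lem:coarse}
Fix $\rho>0$. From the observations involving $\VV_0$ one can compute symmetric numbers $\Delta_{ij}$, $i,j\notin\VV_0$, such that w.h.p.\ $|\Delta_{ij}-\min\{\dist(X_i,X_j),1/\Lambda\}|\le\rho$ for all $i,j$.
\end{Lemma}
\begin{proof}
Let $\rho_2\ll\rho_1\ll\rho$ be constants. On $\VV_0\times\VV_0$ let $M_{ij}=p(\dist(X_i,X_j))$, and let $Z=Y/s$ with zero diagonal. W.h.p.\ $\|Z-M\|_{\rm op}\lesssim n\eps$.
Partitioning $\MM$ into $J=O(\rho_2^{-d})$ sets of diameter at most $\rho_2$ gives a matrix $M'$ of rank at most $J$ with $\|M'-M\|_F\le C\rho_2n$. Let $\hat M$ be the best approximation of $Z$ of rank at most $J$. Expanding $\|Z-\hat M\|_F^2\le\|Z-M'\|_F^2$ gives
\[
\|\hat M-M\|_F^2\le\|M'-M\|_F^2+2\sqrt{2J}\,\|Z-M\|_{\rm op}\|\hat M-M'\|_F .
\]
Hence $\|\hat M-M\|_F\le C\rho_2n$ for large $n$.

By \eqref{eq:balls}, every ball of radius $\rho_1$ contains $N_1=\lfloor c\rho_1^dn\rfloor$ points of $\VV_0$. Let $G_i$ be the set of indices of the $N_1$ largest entries in row $i$ of $\hat M$. For a set $G$, write $\bar p(x,G)$ for the average of $p(\dist(x,X_j))$ over $j\in G$.

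Fix $x\in\MM$. For some $i$ with $X_i\in B(x,\rho_1)$, row $i$ of $\hat M-M$ has norm at most $C\rho_2n/\sqrt{N_1}$. Its average over any $N_1$ indices is then at most $C\rho_2n/N_1\le\rho_1$ in absolute value. Comparing $G_i$ with $N_1$ points of $B(x,\rho_1)$ gives $\bar p(x,G_i)\ge p(0)-C\rho_1$.

For $a\notin\VV_0$, let $\bar Y(a,G_i)$ be the average of $Y_{aj}/s$ over $G_i$. These observations are independent of the sets $G_i$, so w.h.p.\ $\bar Y(a,G_i)=\bar p(X_a,G_i)+o(1)$ for all $a$ and $i$. Let $G(a)$ maximize $\bar Y(a,\cdot)$. Then $\bar p(X_a,G(a))\ge p(0)-C\rho_1$.
Since $p(0)-p(t)\ge ct$ on $[0,\Lambda]$, the average distance from $X_a$ to the points of $G(a)$ is $O(\rho_1)$. Consequently $\bar Y(a',G(a))=p(\dist(X_a,X_{a'}))+O(\rho_1)$. It remains to clip this value to $[p(1/\Lambda),p(0)]$, invert $p$, and symmetrize.
\end{proof}

\begin{Lemma}\label{lem:weights}
W.h.p.\ the weights \eqref{eq:weights} are well defined and $|w_i(u)|\lesssim1/N$.
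Let $(a_t,\varphi_t)$ be a fixed measurable family of functions, indexed by a measure space. Assume that $a_t$ is supported in $B_{R_*}$, and that $\varphi_t$ has $\mathcal C^k$ norm at most $C$ on the $2\sqrt d\,\ell$-neighborhood of that support. Then w.h.p.
\[
\Big|\iint a_t(u)\Big(\sum_iw_i(u)\varphi_t(u_i)-\varphi_t(u)\Big)du\,dt\Big|\lesssim\int\tn{a_t}\,dt .
\]
\end{Lemma}
\begin{proof}
\emph{The design.} By \eqref{eq:bernstein} and Hoeffding's inequality for the random split, w.h.p.\ $|u_i'-u_i|\lesssim\eps=o(\ell)$ for all $i$. By \eqref{eq:scales} and \eqref{eq:balls}, every subcube contains at least $cn\ell^d$ of the $u_i'$, so the selection is possible. From now on we condition on the $u_i'$.
Let $G=N^{-1}\sum_i\zz(u_i)\zz(u_i')^T$. It differs by $O(1/A_0)+o(1)$ from the Gram matrix of the monomials on the unit cube. So $\|G^{-1}\|\lesssim1$ when $A_0$ is large.

\emph{The noisy monomials.} The vectors $\ee_i=\hat\zz_i-\zz(u_i)$ are independent, and their constant coordinate is $0$. We claim that
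\begin{equation}\label{eq:e}
|\ee_i|\lesssim\frac\eps\ell\ \text{ w.h.p.},\qquad\EE|\ee_i|^2\lesssim\frac1{sn\ell^2},\qquad|\EE\ee_{i,\alpha}|\lesssim\frac{\mathbf 1\{|\alpha|\ge2\}}{n\ell^2}.
\end{equation}
Each coordinate of $\ee_i$ is a bounded combination of products of $q\ge1$ coordinates of the vectors $(\hat u_i^{(\beta)}-u_i)/\ell$, with distinct colors $\beta$. Each such coordinate is $O(\eps/\ell)$ w.h.p., and has $L^{2k}$ norm $O((sn\ell^2)^{-1/2})$ by Rosenthal's inequality. This gives the first two bounds.

For the third, write each factor as a sum over $j$ of the independent centered terms
\[
\frac1{N_0\ell}\Big(k\mathbf 1\{\text{color}=\beta\}\frac{Y_{ij}}s-\frac{\EE Y_{ij}}s\Big).
\]
A product of $q$ such terms has mean zero unless each index $j$ in it occurs at least twice. There are $O(n^{q/2})$ such products, and none if $q=1$. Each has mean $O((n\ell)^{-q})$, because indicators of distinct colors annihilate each other, so that no higher power of $Y_{ij}/s$ appears. The total is $O((n\ell^2)^{-q/2})$, which proves \eqref{eq:e}.

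We may replace $\ee_i$ by $0$ whenever the first bound in \eqref{eq:e} fails. W.h.p.\ this changes nothing, and by Cauchy--Schwarz it changes the means by less than any prescribed power of $1/n$. Bernstein's inequality and \eqref{eq:scales} then give, w.h.p.\ for all cubes,
\[
\|\hat G-G\|\lesssim\frac\eps{\ell\sqrt N}+\frac1{n\ell^2}\lesssim h^{k-2}.
\]
Here we used $\eps/\sqrt N\asymp\nu\ell^{-d/2}=h^{k-d/(2k)}$ and $d/2+1<k$. In particular $\|\hat G^{-1}\|\lesssim1$ and $|w_i|\lesssim1/N$.

\emph{Reproduction.} Near a cube that meets the support of $a_t$, Taylor's formula gives $\varphi_t=\mathbf b_t^T\zz+O(\ell^k)$, with $|\mathbf b_{t,\alpha}|\lesssim\ell^{|\alpha|}$. By \eqref{eq:weights}, $\sum_iw_i(u)\zz(u_i)=G\hat G^{-1}\zz(u)$. Therefore
\begin{align*}
\sum_iw_i(u)\varphi_t(u_i)-\varphi_t(u)&=\mathbf b_t^T(G-\hat G)\hat G^{-1}\zz(u)+O(\ell^k)\\
&=-\frac1N\sum_i(\mathbf b_t^T\ee_i)\,\zz(u_i')^TG^{-1}\zz(u)+O(\ell^k+h^{2k-4}).
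\end{align*}
The remainder is $O(h^{k+1})$. Multiplying the main term by $a_t$ and integrating gives a sum of independent variables $Z_i$. Let $A_i$ be $N^{-1}$ times the integral of $|a_t(u)|$ over $t$ and over the cube of $i$. By \eqref{eq:e},
\[
|Z_i|\lesssim\eps A_i,\qquad\EE Z_i^2\lesssim A_i^2/(sn),\qquad|\EE Z_i|\lesssim A_i/n .
\]
Moreover,
\[
\sum_i A_i\lesssim\int\|a_t\|_1dt,\qquad \Big(\sum_i A_i^2\Big)^{1/2}\lesssim \frac1{\sqrt n}\int\|a_t\|_2dt,\qquad \max_i A_i\lesssim \frac1n\int\|a_t\|_\infty dt .
\]
By Bernstein's inequality, w.h.p.
\[
\Big|\sum_iZ_i\Big|\lesssim\int\Big(\frac{\|a_t\|_1}n+\nu\|a_t\|_2+\frac{\eps\log n}n\|a_t\|_\infty\Big)dt .
\]
By \eqref{eq:scales}, $1/n\le h^{k+1}$ and $\eps\log n/n=\nu\log n/\sqrt n\le\nu h^{d/2}$. This completes the proof.
\end{proof}

\section{Supporting lemmas for Step 2}
\subsection{From distances to a metric}
\begin{Lemma}\label{lem:metric}
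There is a constant $\theta_1>0$ with the following property. Let $R\le R_0$ be a constant and $H=o(1)$. From any $\widetilde Q$ with $|\widetilde Q-Q|\lesssim H^k$ on $\PP(R)$, one can compute a metric $\hat g$ on $B_{\theta_1R}$ such that $\|\hat g-g\|_{\mathcal C^j}\lesssim H^{k-1-j}$ for $0\le j\le4$.
\end{Lemma}
\begin{proof}
Let $y_l$ run over the $d(d+1)/2$ points of norm $R/2$ in the directions $e_i$ and $e_i+e_{i'}$, $i<i'$. The eikonal equations
\[
g_x^{-1}\big(\nabla_xQ(x,y_l),\nabla_xQ(x,y_l)\big)=4Q(x,y_l)
\]
form a square linear system for the symmetric matrix $g_x^{-1}$. For $x\in B_{\theta_1R}$ we have $\nabla_xQ(x,y_l)=-2g_0y_l+O(\theta_1R+R^2)$. The tensors $g_0y_l\otimes g_0y_l$ form a basis of the symmetric matrices, with bounded condition number. So for small $\theta_1$ and $R_0$ the system is uniformly invertible, and $g_x$ is a smooth function of the values and gradients of the functions $Q(\cdot,y_l)$ at $x$.

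Define $\hat g$ by the same formula, applied to $K_H*\widetilde Q(\cdot,y_l)$. This function differs from $Q(\cdot,y_l)$ by $O(H^{k-j})$ in $\mathcal C^j$, for $j\le k$. The bounds follow.
\end{proof}

\subsection{From a metric to regression weights}
\begin{Lemma}\label{lem:tube}
Let $R\le R_0$ be a constant, and let $\hat g$ be a metric on $B_R$ with $\|\hat g-g\|_{\mathcal C^4}=o(1)$. Put $\tau=\|\hat g-g\|_{\mathcal C^1}$, and let $(x_0,y_0)\in\PP(R/100)$ and $h\le H\le1$.
From $\hat g$ alone one can construct a function $\omega$, supported in $\{(x,y)\in B_{R/5}^2:|x-y|\ge R/50\}$, such that
\[
\|\omega\|_1\lesssim H^{-1},\qquad\|\omega\|_2\lesssim\kappa H^{-d/2},\qquad\|\omega\|_\infty\lesssim H^{-d},
\]
\[
\Big|\iint\omega Q-Q(x_0,y_0)\Big|\lesssim H^k+\tau^2/H .
\]
\end{Lemma}

The idea is that $Q(x_0,y_0)$ is essentially the integral of $g$ over a thin tube. By \eqref{eq:key}, this integral can be read from derivatives of $Q$ along geodesics. We choose test functions that are almost constant along the geodesics crossing the tube, so that the differentiation costs almost nothing.

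\begin{proof}
Geodesics and exponential maps refer to $\hat g$. We write $A:A'$ for the contraction of two symmetric matrices.

\paragraph{1. From test functions to weights.}
Let $f(x,v)$ be a $\mathcal C^1$ function supported in $\{x\in B_{R/25},\ R/40\le|v|\le3R/20\}$. Define
\[
\pi f(x)=\int f(x,v)\,v\otimes v\,dv,\qquad\langle f\rangle=|f|+|\mathsf Xf|+|v\cdot\nabla_vf|,
\]
where $\mathsf X=v\cdot\nabla_x-\hat\Gamma_x(v,v)\cdot\nabla_v$ generates the geodesic flow. Put
\[
\tilde f(x,y)=f(x,V(x,y))\,|\det\partial_yV(x,y)|,\qquad\omega=-\operatorname{div}_x(\tilde fV)-\tilde f .
\]
Then $\omega$ has the required support. Integrate by parts in $x$, apply \eqref{eq:key} and Lemma \ref{lem:geodesics}, and change variables from $y$ to $v=V(x,y)$. This gives
\begin{equation}\label{eq:dual}
\iint\omega Q=\int\pi f:g\,dx+O(\tau^2\|f\|_1).
\end{equation}
Along a geodesic $\gamma$ starting at $y$ we have $V(\gamma(t),y)=t\gamma'(t)$. Hence $V\cdot\nabla_x[f(x,V)]=(\mathsf Xf+v\cdot\nabla_vf)(x,V)$. It follows that $\|\omega\|_q\lesssim\|\langle f\rangle\|_q$ for all $q$.

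The map $\pi$ has a simple right inverse. The monomials $v_iv_{i'}$, $i\le i'$, are linearly independent on the annulus $R/20\le|v|\le R/10$. So there is a smooth matrix function $\Theta$, supported there, such that for every symmetric tensor field $T$
\begin{equation}\label{eq:local}
f=T(x):\Theta(v)\quad\text{satisfies}\quad\pi f=T,\qquad\langle f\rangle\lesssim|T|+|\nabla T| .
\end{equation}

\paragraph{2. The tube.}
Let $\mathcal K$ be a Schwartz function whose Fourier transform is real, even, compactly supported and equal to $1$ near $0$. Let $\chi\in\mathcal C^\infty_c(B_{R/100})$ equal $1$ near $0$. Let $\gamma_b$ be the geodesic from $y_0+b$ to $x_0+b$. For a function $\varphi$, define the tensor field $\Phi[\varphi]$ by
\[
\int\Phi[\varphi]:A\,dx=\int_0^1\!\!\int\chi(b)\varphi(b)\,A_{\gamma_b(t)}\big(\gamma_b'(t),\gamma_b'(t)\big)\,db\,dt
\]
for all continuous symmetric $A$. By Lemma \ref{lem:geodesics} and the vanishing moments of $\mathcal K$,
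\[
\int\Phi[\mathcal K_H]:g=\int\chi(b)\mathcal K_H(b)\,Q(x_0+b,y_0+b)\,db+O(\tau^2)=Q(x_0,y_0)+O(H^k+\tau^2).
\]
In view of \eqref{eq:dual}, it suffices to solve $\pi f=\Phi[\mathcal K_H]$ so that $\langle f\rangle$ obeys the three norm bounds.

Put $\Psi=\mathcal K-\mathcal K_2$, so that $\hat\Psi$ is supported in an annulus. Then $\mathcal K_H=\mathcal K_{\lambda_0}+\sum_\lambda\Psi_\lambda$, where $\lambda=H,2H,\dots,\lambda_0/2$ and $1\le\lambda_0<2$. The field $\Phi[\mathcal K_{\lambda_0}]$ is bounded in $\mathcal C^1$, and \eqref{eq:local} handles it. By summing geometric series, it is enough to solve $\pi f=\Phi[\Psi_\lambda]$ with
\begin{equation}\label{eq:goal}
\|\langle f\rangle\|_1\lesssim\lambda^{-1},\qquad\|\langle f\rangle\|_2\lesssim\kappa\lambda^{-d/2},\qquad\|\langle f\rangle\|_\infty\lesssim\lambda^{-d}.
\end{equation}

\paragraph{3. Backprojection in Euclidean space.}
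Let $z_t=\gamma_0(t)$ and $e_t=\gamma_0'(t)$. Let $J_t=I+O(R)$ be the differential of $b\mapsto\gamma_b(t)$ at $0$, and put $\Psi^t=\Psi(J_t^{-1}\,\cdot)/\det J_t$. Write $e_{t,\zeta}$ for the projection of $e_t$ onto $\zeta^\perp$. For a unit vector $\theta$ and $\xi\in\RR^d$ define
\[
\psi^t(\xi,\theta)=\frac{d-1}{2|\mathbb S^{d-2}|(2\pi)^d}\int_{\theta^\perp}e^{i\zeta\cdot\xi}\,|\zeta|\,\widehat{\Psi^t}(\zeta)\big[(d+1)(\theta\cdot e_t)^2-|e_{t,\zeta}|^2\big]d\zeta .
\]
This function is real. It depends on $\xi$ only through the component $\xi^\perp$ orthogonal to $\theta$, and it is a Schwartz function of $\xi^\perp$ that is smooth in $\theta$.

We use two identities. The first is $\int_{\mathbb S^{d-1}}\int_{\theta^\perp}(\cdot)\,d\zeta\,d\theta=\int_{\RR^d}|\zeta|^{-1}\int_{\mathbb S^{d-1}\cap\zeta^\perp}(\cdot)\,d\theta\,d\zeta$. The second says that, for $e\in\zeta^\perp$, the average of $[(d+1)(\theta\cdot e)^2-|e|^2]\,\theta\otimes\theta$ over $\mathbb S^{d-1}\cap\zeta^\perp$ is $\frac2{d-1}e\otimes e$. Together they show that
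\[
\Phi^t(\xi):=\int_{\mathbb S^{d-1}}\psi^t(\xi,\theta)\,\theta\otimes\theta\,d\theta\quad\text{has Fourier transform}\quad\widehat{\Psi^t}(\zeta)\,e_{t,\zeta}\otimes e_{t,\zeta}.
\]
The matrix $e_t\otimes e_t-e_{t,\zeta}\otimes e_{t,\zeta}$ is $e_t\cdot\zeta$ times a function that is smooth for $\zeta\ne0$. Hence
\begin{equation}\label{eq:S}
\Psi^t\,e_t\otimes e_t-\Phi^t=(e_t\cdot\nabla)S^t
\end{equation}
for a Schwartz tensor field $S^t$. The Schwartz seminorms of $\psi^t,\Phi^t,S^t$ and $\partial_tS^t$ are bounded uniformly in $t$, because $e_t,J_t$ and their derivatives in $t$ are bounded.

\paragraph{4. Transfer to normal coordinates.}
Use the coordinates $x=\exp_{z_t}\xi$ and $v=d_\xi\exp_{z_t}(\eta)$, and put $\theta=\eta/|\eta|$. Fix a smooth $\chi_1$ supported in $[R/20,R/10]$ with $\int\chi_1(u)u^{d+1}du=1$. Define
\[
f^t(x,v)=(\det d_\xi\exp_{z_t})^{-2}\,\chi(\xi)\,\chi_1(|\eta|)\,\lambda^{-d}\psi^t(\xi/\lambda,\theta),\qquad f^*=\int_0^1f^t\,dt .
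\]
Then $\pi f^t$ is exactly the push-forward of the tensor density $\chi\Phi^t_\lambda$ under $\exp_{z_t}$.

In these coordinates $\mathsf X=\eta\cdot\nabla_\xi-\Gamma^t_\xi(\eta,\eta)\cdot\nabla_\eta$, where the Christoffel symbols $\Gamma^t$ are Lipschitz in $\xi$. Lines through the origin are geodesics, so $\Gamma^t_\xi(\eta,\eta)=0$ when $\xi$ is parallel to $\eta$. Therefore $|\Gamma^t_\xi(\eta,\eta)|\lesssim|\xi^\perp|$.
Both $\eta\cdot\nabla_\xi$ and $\eta\cdot\nabla_\eta$ annihilate $\psi^t(\xi/\lambda,\theta)$. A general derivative in $\eta$ costs a factor $O(1/\lambda)$, and in $\mathsf X$ it is multiplied by $|\xi^\perp|$. Consequently, with $D_0=2d+2$,
\[
\langle f^t\rangle\lesssim U^t:=\lambda^{-d}(1+|\xi^\perp|/\lambda)^{-D_0}\,\mathbf 1\{|\xi|\le R/100,\ R/20\le|\eta|\le R/10\}.
\]

\paragraph{5. The norms of $\langle f^*\rangle$.}
Clearly $\|U^t\|_\infty\le\lambda^{-d}$ and $\|U^t\|_1\lesssim\lambda^{-1}$. For the $L^2$ norm, fix $t,t'$ and $\delta\ge\lambda$. Consider the points $(x,v)$ in the supports of $U^t$ and $U^{t'}$ at which $|\xi^\perp|\le\delta$ in both coordinate systems.

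In the coordinates at $z_t$, the geodesic with initial data $(\xi-\xi^\perp,\eta)$ runs along the line $\RR\theta$, and it reaches the origin at a time in $[-1,1]$. By Lipschitz dependence on the initial data, the geodesic of $(x,v)$ stays within $C\delta$ of this line during $[-1,1]$. By the same argument at $z_{t'}$, it passes within $C\delta$ of $z_{t'}$ during this time.
So the vector $\exp_{z_t}^{-1}(z_{t'})$, whose length is at least $c|t-t'|$, lies within $C\delta$ of $\RR\theta$. This confines $\theta$ to a set of measure $O(\min\{1,\delta/|t-t'|\}^{d-1})$. For each $\eta$, the admissible $\xi$ have measure $O(\delta^{d-1})$.

Summing over $\delta=2^j\lambda$, $j\ge0$, we obtain
\[
\iint U^tU^{t'}\lesssim\lambda^{-d-1}\big(1+|t-t'|/\lambda\big)^{1-d}.
\]
The integral of this bound over $t,t'$ is $O(\lambda^{-d})$ for $d\ge3$, and $O(\lambda^{-2}\log(2/\lambda))$ for $d=2$. This is the only source of the factor $\kappa$. Thus $f^*$ satisfies \eqref{eq:goal}.

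\paragraph{6. The remainder.}
It remains to treat $T=\Phi[\Psi_\lambda]-\pi f^*$, which is supported in $B_{R/25}$. Let $M_\lambda(x)=\lambda^{1-d}(1+|x|/\lambda)^{-D_0}$. Call a field $E$ \emph{small at $z$} if $|E|+\lambda|\nabla E|\lesssim M_\lambda(\cdot-z)$.

Let $\Xi$ be a $\mathcal C^2$-bounded diffeomorphism of $B_{R/100}$ onto its image, with $\Xi(0)=z$, $d\Xi=I+O(R)$ and $d\Xi(0)=J$. Let $a$ be a $\mathcal C^1$-bounded function supported in $B_{R/100}$, and let $\varphi$ be a Schwartz function. Then
\[
(a\varphi_\lambda)(\Xi^{-1}x)-a(0)\,\varphi_\lambda(J^{-1}(x-z))
\]
is small at $z$. On the image of $\Xi$ this follows from the mean value theorem and the rapid decay of $\varphi$, since $\Xi^{-1}x-J^{-1}(x-z)$ is $O(|x-z|^2)$ and has derivative $O(|x-z|)$. Outside the image $|x-z|\ge c$, and rapid decay suffices.

Apply this entrywise to $\Xi(b)=\gamma_b(t)$ and to $\Xi=\exp_{z_t}$, absorbing $\chi$, the Jacobians and the tensor factors into $a$. By \eqref{eq:S},
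\[
T(x)=\int_0^1\Big(\lambda\,(e_t\cdot\nabla)(S^t_\lambda)(x-z_t)+E^t(x)\Big)dt,
\]
where $E^t$ is small at $z_t$. Since $z_t'=e_t$,
\[
(e_t\cdot\nabla)(S^t_\lambda)(x-z_t)=(\partial_tS^t)_\lambda(x-z_t)-\frac d{dt}\big[S^t_\lambda(x-z_t)\big].
\]
The fields $\lambda S^t_\lambda(\cdot-z_t)$ and $\lambda(\partial_tS^t)_\lambda(\cdot-z_t)$ are small at $z_t$. Therefore
\[
|T|+\lambda|\nabla T|\lesssim M_\lambda(\cdot-z_0)+M_\lambda(\cdot-z_1)+\int_0^1M_\lambda(\cdot-z_t)\,dt .
\]
Hence $\|T\|_q+\|\nabla T\|_q\lesssim\lambda^{-1}\|M_\lambda\|_q\lesssim\lambda^{d/q-d}$ for $q=1,2,\infty$. By \eqref{eq:local}, the function $f=f^*+T:\Theta$ satisfies $\pi f=\Phi[\Psi_\lambda]$ and \eqref{eq:goal}. This completes the proof.
\end{proof}
\end{appendices}
\end{document}
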